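\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sfp}{\mathsf{p}}
\newcommand{\sR}{\mathsf{R}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\spn}{span}

\title{Stationary vortex knots of arbitrary shape for Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given any smooth link in $\R^3$ and any nonzero circulations, we construct stationary solutions of the Euler equations with finite energy whose vorticity is supported in an arbitrarily thin neighborhood of the link. The vorticity is a sheet carried by finitely many tori: a thin tube along each component, and some unknotted rings inside an arbitrarily small ball. Outside any prescribed connected neighborhood of the link, the velocity is arbitrarily close to the Biot--Savart field of the link. The proof combines a desingularization theorem for equilibria of the nonlocal vortex filament model with the construction of balanced clusters of rings whose field can be prescribed.
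\end{abstract}

\maketitle

\section{Introduction}

We ask which closed curves can carry a thin stationary vortex in an ideal fluid that is irrotational elsewhere and at rest at infinity. The velocity $u$ and the pressure $p$ must solve
\begin{equation}\label{Euler}
\dive(u\otimes u)+\nabla p=0,\qquad \dive u=0,\qquad\text{in }\R^3,
\end{equation}
in the sense of distributions. The singular object to be approximated is the Biot--Savart field of an oriented closed curve $\gamma$,
\begin{equation}\label{BS}
B[\gamma](x)=\frac12\int\frac{\gamma'(\sigma)\times(x-\gamma(\sigma))}{|x-\gamma(\sigma)|^3}\,d\sigma,
\end{equation}
whose circulation around $\gamma$ is $2\pi$.

In the plane the singular objects are point vortices. Hmidi and Mateu \cite{HM} turned vortex pairs into steady patches, Garc\'ia \cite{G} did the same for the Thomson polygon, and Hassainia and Wheeler \cite{HW} treated general nondegenerate equilibria. The polygon has its origin in a three--dimensional question. For J.~J.~Thomson \cite{T} it was the cross section of a family of linked vortex rings, which he studied after Kelvin's proposal that knotted and linked vortices can persist without change of form \cite{K1,K2}.

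Most rigorous results on thin vortices in space rely on a continuous symmetry. We refer to \cite{F} for rings, to Meyer and Seis \cite{MeS} for rings bounded by a vortex sheet, to \cite{DDMW} for helices, to \cite{GHH} for leapfrogging rings and to \cite{Ga} for a compactly supported flow. Kida \cite{Ki} found torus knots that move rigidly under the binormal flow, which is an approximate model. For the Euler equations, Enciso and Peralta-Salas \cite{EP1,EP2} realized every link by vortex lines and by thin vortex tubes of Beltrami fields. The vorticity of those fields fills the whole space, and their energy is necessarily infinite \cite{N}. Equilibria in knotted solid tori were obtained in \cite{ELP,EPP}, where the torus is held by a wall or by an external current. Convex integration gives many stationary weak solutions \cite{CS}, but they are very rough.

Our solutions have the following classical form. Let $T_j$ be finitely many disjoint closed solid tori of class $\mathscr C^2$. Inside each of them and in their common exterior, let $u$ be $\mathscr C^1$ up to the boundary, with $\curl u=0$ and $\dive u=0$. Assume that the inner and outer traces $u^-$ and $u^+$ satisfy
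\begin{equation}\label{jump}
u^\pm\cdot N=0,\qquad |u^-|^2-|u^+|^2=\text{constant},\qquad\text{on each }\partial T_j,
\end{equation}
where $N$ is the outer unit normal. Adding a suitable constant to $-|u|^2/2$ in each $T_j$ gives a continuous pressure, and \eqref{Euler} holds. The vorticity is the measure $N\times(u^+-u^-)\,dS$. If moreover $u\in L^2\cap L^\infty(\R^3)$ and $u^+-u^-$ vanishes nowhere, we call $u$ a \emph{stationary flow with vortex tubes $T_j$}. The main result is the following.

\begin{theo}\label{main}
Let $L=L_1\cup\dots\cup L_J$ be a smooth oriented link and let $\Gamma_1,\dots,\Gamma_J$ be nonzero real numbers. Let $O$ be a connected open set containing $L$, let $\mathbb B$ be a closed ball contained in $O\setminus L$, and let $\delta>0$. Then there is a stationary flow $u$ with vortex tubes $T_1,\dots,T_{J'}$, $J'>J$, such that:
\begin{enumerate}
\item For $j\le J$, $T_j$ is a tube of radius less than $\delta$ around a curve that is $\delta$--close to $L_j$ in $\mathscr C^1$. The circulation around $T_j$ differs from $2\pi\Gamma_j$ by less than $\delta$.
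\item The remaining tubes are unknotted, unlinked and contained in $\mathbb B$.
\item $\big|u-\sum_{j\le J}\Gamma_jB[L_j]\big|<\delta$ in $\R^3\setminus O$.
\end{enumerate}
\end{theo}

Taking $\mathbb B$ small and close to $L$, we obtain stationary solutions of finite energy with all their vorticity in an arbitrarily thin neighborhood of $L$. In particular, the Biot--Savart field of any knot, whatever its type and shape, is a limit of such solutions, uniformly outside every neighborhood of the knot.

\begin{rem}
The set $O$ has to be connected. Indeed, a stationary flow has no momentum flux through a closed surface, whereas the field of two coaxial circles in different planes has a nonzero flux through a surface enclosing only one of them.

Let us also say what is not proved. The velocity is discontinuous across the tori. The rings in $\mathbb B$ have large circulations, the velocity may be large in $O$, and we do not know whether the rings can be dispensed with for every link type. No stability is claimed.
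\end{rem}

Let us describe the proof. Consider a tube of radius $\e$ with circulation $2\pi\Gamma$, containing an axial flow of speed $\Gamma W/\e$. The inner and outer velocities are almost orthogonal on its boundary, which makes \eqref{jump} an elliptic equation for the surface, as in the Syrovatskii condition for current sheets. The axial flow also opposes the self--induced motion. If
\begin{equation}\label{W}
W^2=|\log\e|+\tfrac12-2\beta,
\end{equation}
the logarithmic divergence cancels. The limit $\e\to0$ is then the full nonlocal filament model derived formally by Moore and Saffman \cite{MoS}, with a free parameter $\beta\in\R$ for each curve. We prove that every regular equilibrium of this model is a limit of stationary flows. As in the construction of constant mean curvature tubes in \cite{MP}, the center curve is one of the unknowns.

It remains to find an equilibrium containing $L$. There is a harmonic function near $L$ whose gradient holds $L$ at rest. By a Runge argument, an idea that we take from \cite{EP1}, this function can be approximated by the potential of finitely many dipoles in $\mathbb B$. A small vortex ring acts as a dipole. The difficulty is that nothing keeps these rings in place, so the force and the torque on each of them must vanish. We overcome it with concentric coplanar rings, which are at rest for \emph{arbitrary} circulations once their parameters $\beta$ are adjusted. They allow us to add to each dipole some multipoles of very high order. These are almost invisible outside $\mathbb B$, but they are strong enough to cancel all the forces and torques inside it.

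Section \ref{S2} introduces the filament model and Section \ref{S3} contains its desingularization. Concentric rings are studied in Section \ref{S4}, and Theorem \ref{main} is proved in Section \ref{S5}.

\section{Vortex filament model}\label{S2}

A \emph{configuration} consists of finitely many disjoint embedded curves $\gamma_j:\R/\ell_j\Z\to\R^3$, with strengths $\Gamma_j\neq0$ and core parameters $\beta_j\in\R$. We write $t$ for the unit tangent, $\kappa$ for the curvature vector and $dl$ for arc length. Following Rosenhead \cite{R}, let $B_a[\gamma]$ be given by \eqref{BS} with the denominator replaced by $(|x-\gamma(\sigma)|^2+a^2)^{3/2}$. Define
\begin{equation}\label{V}
S[\gamma]=\lim_{a\to0}\Big(B_a[\gamma]\circ\gamma-\tfrac12|\log a|\,t\times\kappa\Big),\qquad
V_j=S[\gamma_j]+\beta_j\,t\times\kappa+\sum_{i\ne j}\frac{\Gamma_i}{\Gamma_j}B[\gamma_i]\circ\gamma_j .
\end{equation}
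The configuration is an \emph{equilibrium} if $t\times V_j=0$ for all $j$. In the presence of an external divergence free field $E$, we add $E\circ\gamma_j/\Gamma_j$ to $V_j$.

Let $\mathcal L$ multiply the $n$--th Fourier coefficient by $\log(2+|n|)$, and set $X^q=\{f:\mathcal Lf\in H^q\}$. The inclusion $X^q\subset H^q$ is compact.

\begin{lem}\label{LS}
If $\gamma\in H^3$ is embedded, the limit in \eqref{V} holds in $L^2$ with an error at most $Ca\|\gamma\|_{H^3}$, where $C$ is locally uniform with respect to the $H^2$ norm. Moreover,
\begin{equation}\label{Sdec}
S[\gamma]=-\frac{\gamma'\times\mathcal L\gamma''}{2|\gamma'|^3}+\mathcal K(\gamma),
\end{equation}
where, for each integer $q\geq2$, $\mathcal K$ is a smooth map from the embedded curves in $H^q$ to $H^{q-2}$. In particular $S$ extends smoothly to the embedded curves in $X^2$.
\end{lem}

\begin{proof}
For $|\tau|\le\ell/2$ put
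\begin{equation}\label{mp}
\sm=\int_0^1\gamma'(\sigma+\lambda\tau)\,d\lambda,\qquad \sfp=\int_0^1\lambda\,\gamma''(\sigma+\lambda\tau)\,d\lambda .
\end{equation}
Then $\gamma(\sigma+\tau)-\gamma(\sigma)=\tau\sm$, $\gamma'(\sigma+\tau)=\sm+\tau\sfp$, and $|\sm|$ is bounded below. Hence
\begin{equation}\label{Ba}
B_a[\gamma]\circ\gamma=\frac12\int_{-\ell/2}^{\ell/2}\frac{\tau^2\,\sm\times\sfp}{(\tau^2|\sm|^2+a^2)^{3/2}}\,d\tau .
\end{equation}
If $(\sm,\sfp)$ is frozen at its value $(\gamma',\gamma''/2)$ for $\tau=0$, the right side equals $\frac12(\log(\ell|\gamma'|/a)-1+O(a^2))\,t\times\kappa$. We have $\|\sm-\gamma'\|_{L^\infty}+\|\sfp-\gamma''/2\|_{L^2}\le C|\tau|\|\gamma\|_{H^3}$. So the difference between the true and the frozen integrands is within $C\|\gamma\|_{H^3}\min(1,a^2/\tau^2)$, in $L^2$, of its value at $a=0$. This gives the error bound and the formula
\begin{equation}\label{Sform}
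S[\gamma]=\frac12\int_{-\ell/2}^{\ell/2}\Big(\frac{\sm\times\sfp}{|\sm|^3}-\frac{t\times\kappa}2\Big)\frac{d\tau}{|\tau|}+\frac12\big(\log(\ell|\gamma'|)-1\big)\,t\times\kappa .
\end{equation}
The bracket in the integral equals
$$
\Big(\frac{\sm}{|\sm|^3}-\frac{\gamma'}{|\gamma'|^3}\Big)\times\sfp+\frac{\gamma'}{|\gamma'|^3}\times\Big(\sfp-\frac{\gamma''}2\Big).
$$
The first difference is a smooth matrix function of $(\sm,\gamma')$ applied to $\sm-\gamma'$, and the linear map $\gamma\mapsto\sm-\gamma'$ has norm $O(|\tau|^{1/2})$ from $H^q$ to $\mathscr C^{q-2}$. Thus the first term contributes a smooth map $H^q\to H^{q-2}$. Finally, $\int(\sfp-\gamma''/2)\,d\tau/|\tau|$ is obtained from $\gamma''$ by the Fourier multiplier
$$
\int_{-\ell/2}^{\ell/2}\int_0^1\lambda\big(e^{2\pi in\lambda\tau/\ell}-1\big)\,d\lambda\,\frac{d\tau}{|\tau|}=-\log(2+|n|)+O(1),
$$
and \eqref{Sdec} follows.
\end{proof}

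Let $\mathfrak k$ be the six--dimensional space of Killing fields $K(x)=v+\omega\times x$. We call a linear form on $\mathfrak k$ a \emph{wrench}; it encodes a force and a torque. The wrench exerted by a field $E$ on a curve of strength $\Gamma$ is $K\mapsto\Gamma\oint K\cdot(t\times E)\,dl$.

\begin{lem}\label{Lw}
For fixed $\Gamma$ and $\beta$, the one--form $\dot\gamma\mapsto\sum_j\Gamma_j^2\oint\dot\gamma_j\cdot(t\times V_j)\,dl$ is closed, with or without an external field. Without external field,
\begin{equation}\label{noether}
\sum_j\Gamma_j^2\oint K\cdot(t\times V_j)\,dl=0,\qquad K\in\mathfrak k .
\end{equation}
Moreover, two disjoint curves exert opposite wrenches on each other.
\end{lem}

\begin{proof}
By Lemma \ref{LS}, on finite dimensional families of $H^3$ curves the form is the locally uniform limit, as $a\to0$, of the first variation of
$$
\frac14\sum_{i,j}\Gamma_i\Gamma_j\iint\frac{\gamma_i'(\sigma)\cdot\gamma_j'(\tilde\sigma)\,d\sigma\,d\tilde\sigma}{(|\gamma_i(\sigma)-\gamma_j(\tilde\sigma)|^2+a^2)^{1/2}}+\sum_j\Gamma_j^2\big(\beta_j-\tfrac12|\log a|\big)\,\mathrm{length}(\gamma_j).
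$$
Every term of this functional is invariant under rigid motions. An external field adds the first variation of its flux through the surfaces swept by the curves.
\end{proof}

We now introduce coordinates. Fix reference curves $\gamma_j^0$ parametrized by arc length, with positively oriented periodic orthonormal frames $(\nu_1,\nu_2)$ of their normal bundles. For small functions $\xi_j$ with values in $\R^2$, let $\gamma_j=\gamma^0_j+\xi_{j,1}\nu_1+\xi_{j,2}\nu_2$. Let $(t,n_1,n_2)$ be the Gram--Schmidt orthonormalization of $(\gamma_j',\nu_1,\nu_2)$. The equilibria are the zeros of
$$
F(\xi,\Gamma,\beta)=(V_j\cdot n_1,\,V_j\cdot n_2)_j .
$$
We use $q=12$ with smooth reference curves, and $q=2$ with reference curves of class $\mathscr C^{11}$. In both cases Lemma \ref{LS} shows that $F$ is smooth for $\xi\in X^q$, with values in $H^{q-2}$. The commutator of $\mathcal L$ with multiplication by $\nu_1$ or $\nu_2$ is bounded on $H^{q-2}$. Therefore, at $\xi=0$,
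\begin{equation}\label{Fred}
\partial_\xi F=\Lambda+\text{compact},\qquad \Lambda\xi=\tfrac12\mathcal L(1-\partial_\sigma^2)\xi^\perp ,
\end{equation}
where $\xi^\perp=(-\xi_2,\xi_1)$. Since $\Lambda:X^q\to H^{q-2}$ is an isomorphism, $\partial_\xi F$ is Fredholm of index zero.

At an equilibrium without external field, the range of the full differential $DF$, taken with respect to $(\xi,\Gamma,\beta)$, is annihilated by the forms in \eqref{noether}.

\begin{defi}\label{reg}
An equilibrium of class $H^{12}$, without external field, is \emph{regular} if no nonzero Killing field is tangent to all its curves and, taking it as reference, the range of $DF$ has codimension six in $L^2$.
\end{defi}

The codimension is always at least six when the first condition holds. Tangential variations of an equilibrium do not change $t\times V_j$, and $H^{10}$ is dense in $L^2$. So it is enough to show that the range has codimension at most six for $q=12$, using any smooth reference curves over which the equilibrium is a graph.

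\section{Vortex tubes for Euler equations}\label{S3}

In this section we fix a regular equilibrium $(\gamma^0,\Gamma^0,\beta^0)$, take it as reference, and look for tubes of radius close to $\e$. Put
$$
\alpha=\e^{1/2},\qquad\rho=\e^{1/10},\qquad\eta=\e^{1/100},\qquad R=\e^{-1/5}.
$$
Let $P$ be the projection onto the modes $e^{i\omega\sigma}$ with $|\omega|\le\eta/\e$. We consider configurations with
\begin{equation}\label{ball1}
\xi=P\xi,\qquad\|\xi\|_{X^2}+|\Gamma-\Gamma^0|+|\beta-\beta^0|\le\rho .
\end{equation}

We dilate space by the factor $1/\e$ and omit the index $j$ when possible. The curves become $c(s)=\gamma(\e s)/\e$, with speed $g=|c'|$. In the dilated variables $t,\kappa,n_1,n_2$ refer to $c$. Near $c$ we use the coordinates
\begin{equation}\label{chart}
(s,y)\mapsto c(s)+y_1n_1(s)+y_2n_2(s),\qquad y=r(\cos\theta,\sin\theta).
\end{equation}
We identify $\R^2$ with the normal plane through $(n_1,n_2)$, and write $e_r,e_\theta$ for the polar unit vectors. The tubes are
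\begin{equation}\label{ball2}
T_j=\{r\le1+h_j(s,\theta)\},\qquad\|h_j\|_{H^{7/2}}\le\eta^{-3}\alpha\rho\le\alpha .
\end{equation}

Sobolev norms in $s$ are taken over the whole period $\ell_j/\e$, so that $\e f(\e s)$ has $L^2$ norm $\alpha\|f\|_{L^2}$. The constants in the embedding, product and trace inequalities do not depend on $\e$. A quantity is \emph{negligible} in a given norm if it is $O(\eta\alpha\rho|\log\e|^C)$ for some $C$. Note that
\begin{equation}\label{negl}
\alpha^2R,\qquad\alpha/R,\qquad\rho\|h\|_{H^{7/2}}
\end{equation}
are negligible. Each of $f=g,t,n_1,n_2$ is a regular function of $(\sigma,\xi,\partial_\sigma\xi)$ evaluated at $\sigma=\e s$. Hence \eqref{ball1} and Bernstein's inequality give
\begin{equation}\label{geom}
\|f'\|_{H^5}\lesssim\alpha,\qquad\|f''\|_{H^5}\lesssim\eta\alpha\rho,\qquad|g-1|\lesssim\rho .
\end{equation}
In particular \eqref{chart} is a diffeomorphism for $r\le3R$. With $\varpi=n_1'\cdot n_2$, the Euclidean metric is
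\begin{equation}\label{metric}
g^2(1-\kappa\cdot y)^2ds^2+|dy+\varpi y^\perp ds|^2 .
\end{equation}

Let $W_j>0$ be given by \eqref{W}. We define the velocity outside the tubes and inside $T_j$ by
$$
u^+=\sum_j\Gamma_jB[c_j]+\nabla\varphi^+,\qquad u^-=\Gamma_jW_j\,(g\nabla s+\nabla\varphi^-).
$$
Here $\varphi^+\in\dot H^1$ and the single valued function $\varphi^-$ solve the Neumann problems that make $u^\pm$ divergence free and tangent to the tubes. Both fields are curl free. It remains to make
$$
Q_j=\Gamma_j^{-2}\big(|u^-|^2-|u^+|^2\big)\big|_{\partial T_j}
$$
constant. We first expand the Biot--Savart field.

\begin{lem}\label{LB}
Near $c_j$ write $\Gamma_j^{-1}\sum_i\Gamma_iB[c_i]=e_\theta/r+b$, and let
$$
U(s)=B_1[c_j](c_j(s))+\sum_{i\ne j}\frac{\Gamma_i}{\Gamma_j}B[c_i](c_j(s)).
$$
Then $\|b\|_{H^4(1/3<r<3)}+\|U\|_{H^4}\lesssim\alpha|\log\e|$. Moreover $U'$ and the restriction of $b-U-\frac12(\kappa\cdot e_r)e_\theta$ to $r=1$ are negligible in $H^3$.
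\end{lem}

\begin{proof}
For $i\neq j$ we have $B[c_i](x)=\e B[\gamma_i](\e x)$. This differs from its value at $c_j(s)$ by $O(\e^{3/2})$ in $H^4$, and the $s$--derivative of that value is $O(\e^{3/2})$ as well. For $i=j$, define $\sm$ and $\sfp$ by \eqref{mp} for the curve $c$. Then
$$
B[c](c(s)+y)=\frac12\int\frac{\tau^2\,\sm\times\sfp}{|y-\tau\sm|^3}\,d\tau+\frac12\int\frac{c'(s+\tau)\times y}{|y-\tau\sm|^3}\,d\tau,
$$
where $|\tau|\le\ell/(2\e)$ and $|y-\tau\sm|\gtrsim\langle\tau\rangle:=(1+\tau^2)^{1/2}$. The function $\langle\tau\rangle^3|y-\tau\sm|^{-3}$ is smooth in $(y,\sm)$, uniformly in $\tau$, and we may cut it off outside the region where this lower bound holds. The $s$--derivatives of $y$, $\sm$ and $c'$ are bounded. Thus Taylor's formula and Minkowski's inequality can be applied in $H^4$. In that norm, \eqref{geom} gives $\sfp,\partial_s\sm=O(\alpha)$, $\partial_s\sfp=O(\eta\alpha\rho)$, $c''=O(\alpha)$ and
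\begin{equation}\label{tay}
\big(\sm-c',\,c'(s+\tau)-c'\big)=O(\alpha|\tau|),\qquad \big(\sm-c',\,c'(s+\tau)-c'\big)-\tau\big(\tfrac12c'',c''\big)=O(\eta\alpha\rho\,\tau^2).
\end{equation}

Since $y\cdot c'=0$, we have $|y-\tau\sm|^2=r^2+\tau^2|\sm|^2-2\tau y\cdot(\sm-c')$. Dropping the last term in the first integral costs $\alpha^2\int\tau^4\langle\tau\rangle^{-5}d\tau$, which is negligible. By \eqref{Ba}, what remains is $B_r[c](c(s))$. That formula also shows that it is $O(\alpha|\log\e|)$ and that its $s$--derivative is negligible.

In the second integral we expand to first order in the two differences \eqref{tay}. The error is $O(\eta\alpha\rho\int\tau^2\langle\tau\rangle^{-3}d\tau)$, which is negligible. The terms that are odd in $\tau$ drop out, and extending the integral to $\R$ costs $O(\e^{3/2})$. As $y\cdot c''=g^2\kappa\cdot y$, we are left with
$$
\frac{t\times y}{2}\int_\R\Big(\frac{1}{(r^2+g^2\tau^2)^{3/2}}+\frac32\,\frac{g^2\tau^2\,\kappa\cdot y}{(r^2+g^2\tau^2)^{5/2}}\Big)g\,d\tau=\frac{e_\theta}r+\frac12(\kappa\cdot e_r)e_\theta .\qedhere
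$$
\end{proof}

On the mode $e^{i(m\theta+ks)}$, the inner and outer Dirichlet--to--Neumann operators of the straight unit cylinder have the symbols
$$
\Lambda^-=|k|\frac{I_{|m|}'(|k|)}{I_{|m|}(|k|)},\qquad\Lambda^+=-|k|\frac{K_{|m|}'(|k|)}{K_{|m|}(|k|)},
$$
where $I_m,K_m$ are the modified Bessel functions and $\Lambda^\pm=|m|$ for $k=0$. Let $\mathcal D$ be the Fourier multiplier
$$
\mathcal D(m,k)=W^2\frac{k^2}{\Lambda^-}+\frac{m^2}{\Lambda^+}-1,
$$
where a fraction with zero numerator is zero. Finally, let $F^\e$ be defined as $F$, with $S$ replaced by the expression under the limit in \eqref{V} at $a=\e$.

\begin{pro}\label{PQ}
Under \eqref{ball1} and \eqref{ball2},
\begin{equation}\label{Qexp}
Q_j=W_j^2-1-2\mathcal Dh_j-4\e F_j^\e(\e s)\cdot e_\theta+\mathcal E_j,
\end{equation}
where $\mathcal E_j$ is negligible in $H^{5/2}$. Moreover, $\|\nabla\varphi^+\|_{L^2}\lesssim\alpha|\log\e|^C$ and, on $\partial T_j$, $u^+-\Gamma_je_\theta$ and $u^--\Gamma_jW_jt$ tend to zero uniformly.
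\end{pro}

\begin{proof}
Extend $h$ to a function $H$ supported in $1/2<r<2$, with $\|H\|_{H^4}\lesssim\|h\|_{H^{7/2}}$. Composing \eqref{chart} with $y\mapsto(1+H)y$ sends $r=1$ to $\partial T$. In the new coordinates the Laplace equation reads $\dive(A\nabla\varphi)=0$. By \eqref{metric}, the difference between $A$ and $A_0=\mathrm{diag}(g^{-1},g,g)$ is $O(\alpha)$ in $H^3(r<3)$ and $O(\alpha R)$ in $L^\infty(r<3R)$.

Suppose that $\dive(A\nabla\varphi+G)=f$ on one side of $r=1$, and that $A\nabla\varphi+G$ has normal component $f_0$ on $r=1$. Summing the standard local estimates over pieces of unit length gives
\begin{equation}\label{ell}
\|\nabla\varphi\|_{H^3(r<2)}\lesssim\|\nabla\varphi\|_{L^2(r<3)}+\|G\|_{H^3(r<3)}+\|f\|_{H^2(r<3)}+\|f_0\|_{H^{5/2}},
\end{equation}
where all norms are taken on that side.

\smallskip
\emph{Inner flow.} In the coordinates \eqref{chart}, the product of $g\nabla s$ with the volume density is $(\partial_s-\varpi\partial_\theta)/(1-\kappa\cdot y)$. After flattening, it becomes
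$$
A(g,0,0)=\partial_s-\varpi\partial_\theta+(\kappa\cdot y)\partial_s+Z+O(\alpha^2)\quad\text{in }H^3,\qquad Z=\big(\dive_y(Hy),\,-y\,\partial_sH\big).
$$
The first two fields are divergence free and tangent to $r=1$. The third is tangent and has divergence $\partial_s(\kappa\cdot y)$. This function is negligible and has zero mean on each cross section. By Poincar\'e's inequality in the disc, it defines a negligible linear form for the norm $\|\nabla\psi\|_{L^2}$.

The field $Z$ is divergence free, with normal component $-\partial_sh$. Let $\varphi_1$ solve $\Delta\varphi_1=0$ in the straight cylinder, with $\partial_r\varphi_1=\partial_sh$ on $r=1$. Then $Z+\nabla\varphi_1$ is divergence free and tangent, so $\|\nabla\varphi_1\|_{H^3}\lesssim\|Z\|_{H^3}\lesssim\|h\|_{H^{7/2}}$. By \eqref{negl}, $(A-I)\nabla\varphi_1$ is negligible in $H^3$. The energy estimate and \eqref{ell} now show that $\nabla(\varphi^--\varphi_1)$ is negligible in $H^3$. Since $|g\nabla s|=(1-\kappa\cdot y)^{-1}$, we get on $\partial T$, up to a negligible term,
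\begin{equation}\label{in}
\Gamma^{-2}|u^-|^2=W^2\big(1+2\kappa\cdot e_r+2\partial_s\varphi_1\big),\qquad\partial_s\varphi_1=-\frac{k^2}{\Lambda^-}h .
\end{equation}

\emph{Outer flow.} Let $D$ be the exterior of the tubes. We first note that
\begin{equation}\label{trace}
\|\psi\|_{L^2(\partial D)}^2\lesssim|\log\e|\,\|\nabla\psi\|_{L^2(D)}^2,\qquad\psi\in\dot H^1(D).
\end{equation}
Indeed, reflection across $r=1$, followed by a cutoff towards the mean of $\psi$ over $\{1<r<2\}$ at fixed $s$, extends $\psi$ to $\dot H^1(\R^3)$ with a uniform bound. By duality, the constant in the trace inequality for $\dot H^1(\R^3)$ is the norm of the single layer operator on $L^2(\partial D)$. By Schur's test this is at most $\sup_{x\in\partial D}\int_{\partial D}|x-x'|^{-1}dS(x')\lesssim|\log\e|$.

The potential $\varphi^+$ is characterized by $\int_D\nabla\varphi^+\cdot\nabla\psi=\int_{\partial D}\psi\sum_i\Gamma_iB[c_i]\cdot N\,dS$. By Lemma \ref{LB} and \eqref{metric}, on $\partial T_j$,
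\begin{equation}\label{flux}
\sum_i\Gamma_iB[c_i]\cdot N\,dS=\Gamma_j\big(-\partial_\theta h+g\,U\cdot e_r+f_0\big)\,d\theta\,ds,
\end{equation}
with $f_0$ negligible in $H^{5/2}$. Outside the straight cylinder consider $\varphi_U=U\cdot y/r^2$ and the decaying harmonic function $\varphi_h$ with $\partial_r\varphi_h=\partial_\theta h$ on $r=1$. The vector fields $\nabla\varphi_h$ and $g\nabla_y\varphi_U$ are divergence free, and their radial components on $r=1$ cancel the two main terms of \eqref{flux}.

Let $\chi(r)$ equal $1$ for $r\le R$ and $0$ for $r\ge2R$, with $|\chi'|\lesssim1/R$. We take $\Gamma_j\chi(\varphi_h+\varphi_U)$ as an approximation of $\varphi^+$ near $T_j$. It produces three errors.

First, $(A-I)\nabla(\chi\varphi_h)$, $(A-A_0)\nabla(\chi\varphi_U)$ and $\chi\partial_s\varphi_U$ are negligible in $L^2$ and in $H^3(r<3)$. This follows from $\|\nabla\varphi_h\|_{H^3}\lesssim\|h\|_{H^{7/2}}$, Lemma \ref{LB} and \eqref{negl}. Second, $f_0$ defines a negligible linear form on $\dot H^1(D)$, by \eqref{trace}.

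The third error comes from the cutoff. The function $\varphi_h$ has no mode $m=0$, and $K_{|m|}(|k|r)/K_{|m|}(|k|)\le r^{-|m|}$. Together with Caccioppoli's inequality, this gives $\|\varphi_h\|_{L^2}+R\|\nabla\varphi_h\|_{L^2}\lesssim\|h\|_{L^2}$ on $\{R<r<2R\}$. Now
$$
\int\nabla(\chi\varphi_h)\cdot\nabla\psi-\int\nabla\varphi_h\cdot\nabla(\chi\psi)=\int\chi'\,(\varphi_h\partial_r\psi-\psi\,\partial_r\varphi_h).
$$
In the last term we may subtract from $\psi$ its mean in $\theta$, and the difference has $L^2$ norm $\lesssim R\|\nabla\psi\|_{L^2}$ on that annular region. So the right side is $O(R^{-1}\|h\|_{L^2}\|\nabla\psi\|_{L^2})$. The same computation, with $g\nabla_y$ in place of $\nabla$, gives the bound $O(R^{-1}\|U\|_{L^2}\|\nabla\psi\|_{L^2})$ for $\varphi_U$. Both are negligible.

The energy estimate and \eqref{ell} show that the gradient of the difference between $\varphi^+$ and its approximation is negligible in $L^2(D)$ and in $H^3(r<2)$. Hence on $\partial T$, up to a negligible term,
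\begin{equation}\label{out}
\begin{split}
\Gamma^{-2}|u^+|^2&=1-2h+2b\cdot e_\theta+2\partial_\theta(\varphi_h+\varphi_U)\\
&=1+2\Big(\frac{m^2}{\Lambda^+}-1\Big)h+\kappa\cdot e_r+4U\cdot e_\theta .
\end{split}
\end{equation}

Finally, $\kappa\cdot e_r=(t\times\kappa)\cdot e_\theta$ and $(1-2W^2)/4=\beta-\frac12|\log\e|$. Moreover
\begin{equation}\label{Fe}
\e F^\e(\e s)\ \text{ is the normal part of }\ U+\big(\beta-\tfrac12|\log\e|\big)\,t\times\kappa .
\end{equation}
Subtracting \eqref{out} from \eqref{in} gives \eqref{Qexp}. The other assertions are contained in the estimates above.
\end{proof}

We call \emph{bending modes} those with $|m|=1$ and $|k|\le\eta$. Let $\Pi$ be the projection that removes the constant mode and the bending modes.

\begin{lem}\label{LD}
For small $\e$, $\mathcal D(m,k)\gtrsim\eta^2(1+|m|+|k|)$ on the range of $\Pi$.
\end{lem}

\begin{proof}
The recurrence formulas for Bessel functions give $\Lambda^-\le|m|+|k|$, $\Lambda^-(0,k)\le k^2/2$, and $\Lambda^+\le|m|+|k|$ for $m\neq0$. If $|m|\ge2$ and $W^2\ge2$, then
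$$
\mathcal D\ge\frac{2k^2-|k|+m^2-|m|}{|m|+|k|}\gtrsim|m|+|k| .
$$
If $m=0$ and $k\ne0$, then $\mathcal D\ge W^2\max(2,|k|)-1$. If $|m|=1$ and $|k|\ge1$, then $\mathcal D\ge W^2|k|/2-1$. Finally, let $|m|=1$ and $\eta\le|k|\le1$. Since $\Lambda^+=1+k^2|\log|k||+O(k^2)$, we have $\mathcal D\ge k^2(W^2/2-|\log\eta|-C)\ge k^2$.
\end{proof}

We can now desingularize the equilibrium.

\begin{theo}\label{Tdes}
Let $(\gamma^0,\Gamma^0,\beta^0)$ be a regular equilibrium. For every small $\e>0$ there is a stationary flow $u_\e$ with vortex tubes of radius $\e(1+o(1))$ around curves that converge to $\gamma_j^0$ in $\mathscr C^1$. The circulations converge to $2\pi\Gamma_j^0$, and $u_\e\to\sum_j\Gamma_j^0B[\gamma_j^0]$ uniformly outside any neighborhood of the curves.
\end{theo}

\begin{proof}
Let $Y$ be the space of the fields $K\times t$ along $\gamma^0$, $K\in\mathfrak k$, written in the frames $(\nu_1,\nu_2)$. Since $K\cdot(t\times(K\times t))=|K\times t|^2$, the forms \eqref{noether} pair $\mathfrak k$ and $Y$ nondegenerately. Therefore $Y$ is a complement of the range of $DF$. Write $z=(\xi,\Gamma-\Gamma^0,\beta-\beta^0)$. Then $\mathcal A(z,v)=DF\,z-v$, with $v\in Y$, maps onto $L^2$.

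By \eqref{Fred}, $\mathcal A(z,v)=\Lambda\xi+\mathcal C(z,v)$ with $\mathcal C$ compact. The operators $\Lambda\xi+P\mathcal C(z,v)$ converge to $\mathcal A$ in norm, so they have uniformly bounded right inverses $\mathcal G$. Since $\Lambda$ commutes with $P$, the element $(z,v)=\mathcal GPf$ satisfies $\xi=P\xi$ and $P\mathcal A(z,v)=Pf$.

Write the part of $\mathcal E_j$ in the bending modes as $4\e\,\mathcal E_j^\flat(\e s)\cdot e_\theta$. Then $\mathcal E^\flat=P\mathcal E^\flat$ and $\|\mathcal E^\flat\|_{L^2}\lesssim\eta\rho|\log\e|^C$. On the convex set of all $(z,v,h)$ satisfying \eqref{ball1}, \eqref{ball2}, $|v|\le\rho$ and $h=\Pi h$, consider the map
$$
(z,v)\mapsto\mathcal GP\big(DF\,z-F^\e+\mathcal E^\flat\big),\qquad h\mapsto\tfrac12\mathcal D^{-1}\Pi\big(\mathcal E-4\e F^\e(\e s)\cdot e_\theta\big).
$$
We have $\|F-DF\,z\|_{L^2}\lesssim\rho^2$. By Lemma \ref{LS}, $\|F^\e-F\|_{L^2}\lesssim\e\|\gamma\|_{H^3}\lesssim\eta\rho$. So the new $(z,v)$ is $o(\rho)$. By \eqref{Fe}, \eqref{geom} and Lemma \ref{LB}, the $s$--derivative of $\e F^\e(\e s)$ is negligible in $H^3$. Its part with frequencies $|k|>\eta$ is thus $O(\alpha\rho|\log\e|^C)$ in $H^{5/2}$. By Lemma \ref{LD}, the new $h$ is $O(\eta^{-2}\alpha\rho|\log\e|^C)$ in $H^{7/2}$. Hence the set is mapped into itself.

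The variable $(z,v)$ is finite dimensional, and the set is compact if $h$ is given the topology of $H^3$. Along a convergent sequence, the coefficients and the data of the flattened Neumann problems converge uniformly. So the solutions converge in energy, and by \eqref{ell} and interpolation $Q_j$ converges in $L^2$. The map is therefore continuous, and Schauder's theorem gives a fixed point. At this point \eqref{Qexp} becomes
\begin{equation}\label{res}
Q_j=\text{constant}-4\e\,(Pv_j)(\e s)\cdot e_\theta .
\end{equation}

It remains to show that $v=0$. For a Killing field $K$, the vector field $(u\cdot K)u-\frac12|u|^2K$ is divergence free wherever $u$ is curl and divergence free. As $u^\pm$ are tangent to the tubes and $u^+=O(|x|^{-2})$ at infinity, we obtain
$$
\sum_j\Gamma_j^2\int_{\partial T_j}Q_j\,K(\e x)\cdot N\,dS=0,\qquad K\in\mathfrak k.
$$
The constants in \eqref{res} do not contribute. We have $N\,dS=(e_r+o(1))\,d\theta\,ds$ uniformly, and $P\to I$ on $Y$. Integrating in $\theta$ gives
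$$
\sum_j(\Gamma_j^0)^2\oint K\cdot(t\times v_j)\,dl=o(|v|\,|K|).
$$
The pairing is nondegenerate, so $v=0$.

Thus \eqref{jump} holds. The surfaces are $H^{7/2}\subset\mathscr C^2$, and the fields are $H^3\subset\mathscr C^1$ up to them. The jump $u^+-u^-$ does not vanish, by Proposition \ref{PQ}. In the original variables the velocity is $\e^{-1}u^\pm(x/\e)$, and the contribution of $\varphi^+$ has $L^2$ norm $O(\e|\log\e|^C)$. Being harmonic, it tends to zero uniformly away from the curves.
\end{proof}

\section{Concentric vortex rings}\label{S4}

Let $C_R$ be the counterclockwise circle of radius $R$ centered at the origin in the plane $x_3=0$. If $\psi$ is harmonic near the origin, the mean value expansion for discs shows that the flux of $\nabla\psi$ through $C_R$ is
\begin{equation}\label{piz}
\sum_{p\ge0}c_pR^{2p+2}\,\partial_3^{2p+1}\psi(0),\qquad c_p=\frac{(-1)^p\pi}{4^p\,p!\,(p+1)!} .
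\end{equation}
For $|x|>R$, $B[C_R](x)$ is $-\frac12\nabla_x$ of this flux for $\psi=|x-\cdot|^{-1}$. On the axis, $B[C_R]=\pi R^2(R^2+x_3^2)^{-3/2}e_3$. Expanding the harmonic function $B[C_R]\cdot e_3$ in Legendre polynomials $P_n$, we find in the plane $x_3=0$, for $\varrho=|x|>R$,
\begin{equation}\label{plane}
B[C_R]=-\pi\sum_{p\ge0}b_pR^{2p+2}\varrho^{-2p-3}\,e_3,\qquad b_p=-\binom{-3/2}{p}P_{2p+2}(0).
\end{equation}
The $b_p$ are positive rational numbers of at most polynomial growth, and $b_0=\frac12$.

Take radii $R_0<\dots<R_d$ and any nonzero strengths $\Gamma=(\Gamma_0,\dots,\Gamma_d)$. On $C_{R_i}$, every term of $V_i$ is a constant multiple of $e_3$, and $t\times\kappa=e_3/R_i$. So there is a unique $\beta(\Gamma)$, smooth in $\Gamma$, for which all the $V_i$ vanish. The exterior field of this equilibrium is determined by the moments
$$
M_p(\Gamma)=\sum_{i=0}^d\Gamma_iR_i^{2p+2},
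$$
and $(M_0,\dots,M_d)$ is a linear coordinate system on $\R^{d+1}$. We need the equilibrium to be nondegenerate at a point where the first moments vanish.

\begin{pro}\label{Prings}
For every $d\ge1$ there are radii $R_0<\dots<R_d$ and nonzero strengths $\Gamma^*$ with $M_0=\dots=M_{d-1}=0$ and $M_d=1$, such that the kernel of $\partial_\xi F$ at this equilibrium has dimension five. It consists of the translations and the tilts, and the range is the annihilator of the corresponding five forms in \eqref{noether}.
\end{pro}

\begin{proof}
\emph{A free ring.} We start with the linear theory of one ring, which goes back to \cite{T}. For curves of period $2\pi$, put $D=2|\sin(\tau/2)|$. Then \eqref{Sform} can be written as
$$
S[\gamma]=\frac12\int_{-\pi}^{\pi}\Big(\frac{\gamma'(\sigma+\tau)\times(\gamma(\sigma)-\gamma(\sigma+\tau))}{|\gamma(\sigma)-\gamma(\sigma+\tau)|^3}-\frac{t\times\kappa}{2D}\Big)d\tau+\Big(\frac12\log|\gamma'|-\beta_*\Big)t\times\kappa,
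$$
for a constant $\beta_*$. The integrand vanishes for $C_1$, so this ring is at rest for $\beta=\beta_*$. Displace it by $(u\,e_\varrho+v\,e_3)e^{in\sigma}$ with $n\ge0$; the negative modes are conjugate. The normal part of the variation of the first fraction has even part $(f_nu\,e_3+g_nv\,e_\varrho)e^{in\sigma}/D$, where
\begin{align*}
f_n&=\frac{\cos n\tau-1+n\sin n\tau\sin\tau}{D^2}-\frac{1+\cos n\tau}4=\sum_{k=1}^{n-1}k\cos k\tau+\frac{2n-1}4\cos n\tau-\frac14,\\
g_n&=\frac{(1-\cos n\tau)\cos\tau-n\sin n\tau\sin\tau}{D^2}=-\sum_{k=1}^{n-1}k\cos k\tau-\frac{n-1}2\cos n\tau-\frac12 .
\end{align*}
The second fraction subtracts the values of $f_n$ and $g_n$ at $\tau=0$, and the logarithm contributes $\frac12u\,e_3$. Let
$$
s_k=\int_{-\pi}^\pi\frac{1-\cos k\tau}{D}\,d\tau=4\sum_{i=1}^k\frac1{2i-1}.
$$
The linearized operator is then $(u,v)\mapsto-\mathsf a_nu\,e_3+\mathsf b_nv\,e_\varrho$, with
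$$
\mathsf a_n=\frac12\sum_{k=1}^{n-1}ks_k+\frac{2n-1}8s_n-\frac12,\qquad \mathsf b_n=\frac12\sum_{k=1}^{n-1}ks_k+\frac{n-1}4s_n .
$$
We have $\mathsf a_0=-\frac12$ and $\mathsf a_1=\mathsf b_0=\mathsf b_1=0$. For $n\ge2$, $\mathsf a_n$ and $\mathsf b_n$ are positive rational numbers. So the kernel has dimension five.

\smallskip
\emph{A ring in an external field.} Add an axisymmetric harmonic field that equals $b(\varrho)e_3$ in the plane $x_3=0$. Its radial component is $b'(\varrho)x_3+O(x_3^2)$, and the ring is at rest for $\beta=\beta_*-b(1)$. The variation of $t\times\kappa$ has normal part $(n^2-1)u\,e_3-n^2v\,e_\varrho$. Hence $\mathsf a_n$ and $\mathsf b_n$ are replaced by $\mathsf a_n+(n^2-1)b(1)-b'(1)$ and $\mathsf b_n+n^2b(1)+b'(1)$. For
\begin{equation}\label{bi}
b(\varrho)=\pi\sum_{p<i}b_p\varrho^{-2p-3},\qquad i\geq1,
\end{equation}
these numbers are
$$
\mathsf a_n+\pi\sum_{p<i}b_p(n^2+2p+2)\qquad\text{and}\qquad\mathsf b_n+\pi\sum_{p<i}b_p(n^2-2p-3).
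$$
The first is positive for all $n$. The second is negative for $n\le1$. For $n\ge2$ it is nonzero, because $\mathsf b_n$ is a nonzero rational number and $\pi$ is irrational. The operator is Fredholm of index zero, so it is invertible.

\smallskip
\emph{Separated radii.} Let $R_i=\mathsf L^i$, $z_i=R_i^2$ and
$$
\Gamma_i^*z_i=A_i:=\prod_{l\neq i}(z_i-z_l)^{-1}.
$$
By Lagrange interpolation the moments have the required values. We let $\mathsf L\to\infty$, and rescale the displacement and the equation of each ring so that its radius becomes one.

For $j>i$ we have $|A_j|\lesssim|A_i|$. The field of the $j$--th ring enters the equation of the $i$--th with size $|A_j/A_i|(R_i/R_j)^3$, which tends to zero. By \eqref{plane}, the rings $j<i$ contribute $-\pi\sum_pb_pm_p\varrho^{-2p-3}$ to $b$. With $y_l=z_l/z_i$, the residue theorem gives
$$
m_p=\sum_{j<i}\frac{A_j}{A_i}y_j^p=\frac1{2\pi\mathrm i}\oint_{|y|=1/4}\frac{y^p}{y-1}\prod_{l\ne i}\frac{1-y_l}{y-y_l}\,dy\ \longrightarrow\ \frac1{2\pi\mathrm i}\oint_{|y|=1/4}\frac{y^{p-i}}{y-1}\,dy .
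$$
The limit is $-1$ for $p<i$ and $0$ otherwise, and $|m_p|\lesssim4^{-p}$. So the $i$--th diagonal block of $\partial_\xi F$ converges to the operator of the free ring if $i=0$, and to the one associated with \eqref{bi} if $i\ge1$.

The block describing the action of the $j$--th displacement on the $i$--th equation has norm $O(|A_j/A_i|)$ if $j<i$, since a displacement changes the dipole moment by a relative amount of its own size. It has norm $O(|A_j/A_i|(R_i/R_j)^3)$ if $j>i$. Multiply the $i$--th unknown and the $i$--th equation by $A_iR_i^{-3/2}$. Then all these blocks are $O(\mathsf L^{-3/2})$. Thus the operator converges in norm to a Fredholm operator with a kernel of dimension five. For large $\mathsf L$ its kernel has dimension at most five, and it contains the translations and the tilts. The claim on the range follows from \eqref{noether}, since the index is zero.
\end{proof}

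\section{Stationary links}\label{S5}

We now build a regular equilibrium that contains $L$. After a small perturbation we may assume that $L$ is real analytic. We may also assume that $O$ is bounded. We take $L$ as reference, with analytic frames, strengths $\Gamma_j$ and $\beta_j=0$. Throughout this section $q=12$.

\begin{lem}\label{Lhold}
There is a harmonic function $\Phi^0$ near $L$ such that $L$ is an equilibrium in the external field $\nabla\Phi^0$, with $\partial_\xi F$ invertible.
\end{lem}

\begin{proof}
Use the analytic coordinates $\gamma^0_j(\sigma)+y_1\nu_1+y_2\nu_2$ near $L_j$. Given analytic periodic functions $a_1,a_2,h_1,h_2$ of $\sigma$, the Cauchy--Kovalevskaya theorem provides a harmonic function near $L_j$ with
$$
\Phi=a_1y_1+\tfrac12h_1y_1^2,\qquad\partial_{y_2}\Phi=a_2+h_2y_1,\qquad\text{on }y_2=0 .
$$
Its gradient on $L_j$ is $a_1\nu_1+a_2\nu_2$. By \eqref{Sform}, $V_j$ is analytic, so we can choose $a_1,a_2$ to obtain an equilibrium.

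By Lemma \ref{Lw}, the linearized operator $\xi\mapsto(\Gamma_j^2(\partial_\xi F_j\,\xi)^\perp)_j$ is symmetric in $L^2$. It is Fredholm of index zero. Changing $h_1,h_2$ adds to it the multiplication by an arbitrary analytic, symmetric, trace free matrix $\mathcal H(\sigma)$. Choose $h_1,h_2$ so that its kernel has minimal dimension. If the kernel contained some $\xi\ne0$, an analytic approximation $\mathcal H$ of $\xi\otimes\xi-\frac12|\xi|^2I$ would satisfy $\int\xi\cdot\mathcal H\xi>0$. After adding $\tau\mathcal H$, the Lyapunov--Schmidt reduction to the kernel would be $\tau$ times a nonzero matrix, plus $O(\tau^2)$. The dimension of the kernel would drop for small $\tau\neq0$, a contradiction.
\end{proof}

Let $\mathcal N\subset O\setminus\mathbb B$ be a closed tubular neighborhood of $L$ near which $\Phi^0$ is harmonic. The set $O\setminus\mathcal N$ is connected. Denote the radius of $\mathbb B$ by $10\varrho_0$, and let $\mathbb B'$ be the concentric open ball of radius $\varrho_0$.

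Given a point $x_k\in\mathbb B'$ and a unit vector $a_k$, we call $x_k+\R a_k$ the $k$--th \emph{axis} and denote by $\sR_k\in\mathfrak k$ the rotation around it. Let $\mathcal Z_k$ be the space of the finite sums
$$
\langle\mu,\psi\rangle=\sum_{p\ge0}\mu_p\,(a_k\cdot\nabla)^{2p+1}\psi(x_k),\qquad\|\mu\|=\sum_{p\ge0}|\mu_p|\,(2p+1)!\,(3\varrho_0)^{-2p-1}.
$$
We call $\mu\in\mathcal Z_k$ a \emph{multipole}, and a \emph{dipole} if only $\mu_0$ is nonzero. Its potential is $\Phi_\mu(x)=-\frac12\langle\mu,|x-\cdot|^{-1}\rangle$. The derivative estimates for harmonic functions give $|\langle\mu,\psi\rangle|\lesssim\|\mu\|\sup|\psi|$ if $\psi$ is harmonic in the ball of radius $4\varrho_0$ around $x_k$, the supremum being taken there. In particular $\|\mu\|$ controls $\Phi_\mu$ and its derivatives outside $\mathbb B$.

By \eqref{piz}, a multipole is a combination of Taylor coefficients, in the radius, of circles around its axis. If $\Psi$ is harmonic and $K\in\mathfrak k$, then $\curl(\nabla\Psi\times K)=\nabla(K\cdot\nabla\Psi)$. So the wrench exerted on $\mu$ by $\nabla\Psi$ is
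\begin{equation}\label{wmu}
K\mapsto\langle\mu,K\cdot\nabla\Psi\rangle .
\end{equation}
It vanishes on $\sR_k$, because $\sR_k=0$ on the axis. By Lemma \ref{Lw}, two multipoles, or a multipole and a curve, exert opposite wrenches on each other.

We say that $(x_k,a_k)_{1\le k\le M}$ are in \emph{general position} if $M\geq3$, the axes are pairwise skew, $a_k\cdot(x_l-x_k)\ne0$ for $l\ne k$, and for each $k$ the distances $|x_l-x_k|$ are distinct. These are open and dense conditions.

\begin{lem}\label{Lrunge}
There are nonzero dipoles $\mu_k^0$ in general position in $\mathbb B'$ such that $\sum_k\nabla\Phi_{\mu^0_k}$ is as close as we wish to $\nabla\Phi^0$ on $\mathcal N$ and to $0$ on $\R^3\setminus O$, uniformly.
\end{lem}

\begin{proof}
By the maximum principle it suffices to approximate on $\mathcal N\cup\partial O$. Let $\mathfrak m$ be a vector measure on this set that annihilates the fields of all dipoles in $\mathbb B'$. The Newtonian potential of $\dive\mathfrak m$ has zero gradient in $\mathbb B'$, hence it is constant in $O\setminus\mathcal N$. Subtracting the constant, we see that $\dive(\mathfrak m|_{\mathcal N})$ is the Laplacian of a distribution supported in $\mathcal N$. Therefore $\mathfrak m|_{\mathcal N}$ annihilates $\nabla\Phi^0$, and the Hahn--Banach theorem gives the approximation. Adding small dipoles if necessary, we reach general position by a small perturbation.
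\end{proof}

We fix such dipoles. By Lemma \ref{Lhold} and the Implicit Function theorem, for $\mu=(\mu_k)_k$ in a small ball around $\mu^0$, with $\mu_k\in\mathcal Z_k$, there is a link $\gamma(\mu)$ close to $L$ that is in equilibrium in the field $\sum_k\nabla\Phi_{\mu_k}$, with $\partial_\xi F$ invertible. It depends smoothly on $\mu$ for the norm $\|\cdot\|$, with locally bounded derivatives. We take the ball so small that every $\mu_k$ is nonzero and the field remains small outside $O$.

Let $\mathsf w_k(\mu)$ be the wrench exerted on $\mu_k$ by the link $\gamma(\mu)$, and $w_{kl}(K)=\langle\mu_k,K\cdot\nabla\Phi_{\mu_l}\rangle$ the one exerted by $\mu_l$. We must solve
\begin{equation}\label{bal}
w_k(\mu):=\mathsf w_k(\mu)+\sum_{l\ne k}w_{kl}=0,\qquad k=1,\dots,M .
\end{equation}
We have $w_{kl}=-w_{lk}$, and this wrench vanishes on $\mathfrak s_{kl}=\spn(\sR_k,\sR_l)$. The link is in equilibrium, so by \eqref{noether} it receives no total wrench from the multipoles. Hence both $(\mathsf w_k)_k$ and $(w_k)_k$ take their values in
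$$
\mathcal W=\Big\{(w_k)_k:\ w_k(\sR_k)=0,\ \sum_kw_k=0\Big\}.
$$

The map $\mathsf w$ and its differential are bounded for the norm $\|\cdot\|$, after reducing the ball. The key point is that the mutual wrenches are discontinuous for this norm, in every direction allowed by the symmetries.

\begin{lem}\label{Lline}
Fix $k$, and nonzero multipoles $\mu_l\in\mathcal Z_l$ and fields $K_l\in\mathfrak k$ for $l\ne k$. If the linear form $\dot\mu\mapsto\sum_{l\neq k}\langle\dot\mu,K_l\cdot\nabla\Phi_{\mu_l}\rangle$ is continuous on $\mathcal Z_k$, then $K_l\in\mathfrak s_{kl}$ for every $l\neq k$.
\end{lem}

\begin{proof}
Let $\psi_l(\tau)$ be the value of $K_l\cdot\nabla\Phi_{\mu_l}$ at $x_k+\tau a_k$. Put $y_l(\tau)=x_k+\tau a_k-x_l$ and $\Delta_l=y_l\cdot y_l$. Then $\psi_l$ is a polynomial times an odd power of $\Delta_l^{-1/2}$. The roots $\tau_l,\bar\tau_l$ of $\Delta_l$ are not real, have nonzero real part, and have modulus $|x_l-x_k|<2\varrho_0$. By general position, the points $\pm\tau_l,\pm\bar\tau_l$ are all distinct.

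The continuity of the form implies that $\sum_l(\psi_l(\tau)-\psi_l(-\tau))$ extends holomorphically to $|\tau|<3\varrho_0$. A loop around $\tau_l$ changes the sign of $\psi_l(\tau)$ and leaves the other terms unchanged. Thus $\psi_l\equiv0$ for each $l$.

Fix $l$, and write $K=K_l$, $a=a_l$, $y=x-x_l$. Let $\Sigma$ be the plane spanned by $a_k$ and $x_k-x_l$. It is also spanned by the real and imaginary parts of $y_*=y_l(\tau_l)$. By general position $a\cdot y_*\ne0$ and $a\notin\Sigma$. The potential $\Phi_{\mu_l}$ is a function $\phi(\zeta,\Delta)$ of $\zeta=a\cdot y$ and $\Delta=y\cdot y$. If $n\geq1$ is the highest order of derivative in $\mu_l$, then
$$
\phi=\Delta^{-n-1/2}\big(c\,\zeta^n+\Delta\cdot\text{polynomial}\big),\qquad c\neq0,
$$
and
$$
K\cdot\nabla\Phi_{\mu_l}=(a\cdot K)\,\partial_\zeta\phi+2\,(y\cdot K(x_l))\,\partial_\Delta\phi .
$$
The most singular term of $\psi_l$ at $\tau_l$ gives $y_*\cdot K(x_l)=0$. So $K(x_l)$ is normal to $\Sigma$, and it is a multiple of $\sR_k(x_l)\neq0$. Subtracting a multiple of $\sR_k$ from $K$ does not change $\psi_l$, and we may assume that $K=\omega\times y$. Now the most singular term gives $(a\times\omega)\cdot y_*=0$. The vector $a\times\omega$ is then orthogonal to $\Sigma$ and to $a$, so it vanishes. Hence $K$ is a multiple of $\sR_l$.
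\end{proof}

We shall also use the following fact:
\begin{equation}\label{tri}
\text{if }K_k-K_l\in\mathfrak s_{kl}\text{ for all }k\ne l,\quad\text{then }\sum_kw_k(K_k)=0\text{ for all }w\in\mathcal W .
\end{equation}
To prove it, note that $c\sR_k+c'\sR_l$ vanishes nowhere when $cc'\neq0$, because the axes are skew. So any three of the $\sR_k$ are linearly independent. Write $K_k-K_l=c_{kl}\sR_k-c_{lk}\sR_l$. Summing around a triangle shows that $c_{kl}=:c_k$ does not depend on $l$. Then $K_k-c_k\sR_k$ does not depend on $k$, and \eqref{tri} follows.

\begin{pro}\label{Pbal}
Equation \eqref{bal} has a solution $\mu^*$ in the chosen ball around $\mu^0$. For $d$ large enough, $\mu^*$ belongs to the space of multipoles with $\mu_{k,p}=0$ for $p\ge d$, and the differential of $w$ at $\mu^*$ maps this space onto $\mathcal W$.
\end{pro}

\begin{proof}
Consider the linear map that sends an antisymmetric family $(w_{kl})$, with $w_{kl}=0$ on $\mathfrak s_{kl}$, to $(\sum_lw_{kl})_k\in\mathcal W$. It is onto, because \eqref{tri} describes the annihilator of its range. Choose a linear right inverse, and denote its value at $-\mathsf v$ by $(\bar w_{kl}(\mathsf v))$. Let $\mathcal Q\subset\mathcal W$ be a closed ball containing the values of $\mathsf w$.

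We claim that there is a continuous map $\mathsf v\mapsto\mu(\mathsf v)$ from $\mathcal Q$ to a finite dimensional part of the ball around $\mu^0$, such that $w_{kl}=\bar w_{kl}(\mathsf v)$ for all $k\ne l$. Take $\mu_1=\mu_1^0$, and suppose that $\mu_l(\mathsf v)$ has been chosen for $l<k$. The conditions $w_{kl}=\bar w_{kl}(\mathsf v)$, $l<k$, prescribe the values of $4(k-1)$ linear forms on $\mathcal Z_k$. By Lemma \ref{Lline}, no nontrivial combination of these forms is continuous. So they are independent, and their common kernel is dense by the Hahn--Banach theorem. For each $\mathsf v$ there is therefore a solution $\mu_k$ as close as we wish to $\mu_k^0$. By independence, it extends to a continuous solution for nearby $\mathsf v$, with values in a finite dimensional space. The conditions are affine in $\mu_k$, so a finite partition of unity on $\mathcal Q$ gives $\mu_k(\mathsf v)$. This proves the claim.

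Now $w(\mu(\mathsf v))=\mathsf w(\mu(\mathsf v))-\mathsf v$. By Brouwer's theorem, it vanishes at some point of $\mathcal Q$, and this gives $\mu^*$.

Suppose that $(K_k)_k$ annihilates the range of the differential of $w$ at $\mu^*$. A variation $\dot\mu$ of $\mu_k$ alone gives
$$
\sum_{l\ne k}\langle\dot\mu,(K_k-K_l)\cdot\nabla\Phi_{\mu_l^*}\rangle=-\sum_l(D\mathsf w_l\,\dot\mu)(K_l).
$$
The right side is continuous in $\dot\mu$. Lemma \ref{Lline} yields $K_k-K_l\in\mathfrak s_{kl}$, and by \eqref{tri} the family $(K_k)$ annihilates $\mathcal W$. So the differential is onto. As $\mathcal W$ has finite dimension, finitely many orders $p$ suffice.
\end{proof}

The last step replaces each multipole by a small copy of the rings of Section \ref{S4}.

\begin{pro}\label{Pglue}
For every small $\lambda>0$ there is a regular equilibrium made of a link with strengths $\Gamma_j$ and of $M(d+1)$ unknotted and unlinked rings in $\mathbb B'$. As $\lambda\to0$, the link converges to $\gamma(\mu^*)$, and the field of the rings converges to $\sum_k\nabla\Phi_{\mu_k^*}$ uniformly outside $\mathbb B$.
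\end{pro}

\begin{proof}
Take the radii and the strengths $\Gamma^*$ of Proposition \ref{Prings}. Let $F^\circ(\xi,\Gamma)$ be the map $F$ for these rings with $\beta=\beta(\Gamma)$, so that $F^\circ(0,\Gamma)=0$. Let $\mathcal X$ be a closed complement of the kernel of $\partial_\xi F^\circ(0,\Gamma^*)$, and $\Pi^\circ$ a bounded projection onto its range.

\smallskip
\emph{The clusters.} Given $\mu_k\in\mathcal Z_k$ with $\mu_{k,p}=0$ for $p\geq d$, define $\Gamma^k\in\R^{d+1}$ by
$$
c_pM_p(\Gamma^k)=\lambda^{2d-2p-1}\mu_{k,p}\quad(p<d),\qquad M_d(\Gamma^k)=1 .
$$
It is a polynomial in $\lambda$ and equals $\Gamma^*$ at $\lambda=0$. Given also $\zeta_k\in\mathcal X$, we form the $k$--th \emph{cluster} as follows. We displace the rings by $\lambda^{2d+2}\zeta_k$, contract them by the factor $\lambda$, and apply a rigid motion taking $(0,e_3)$ to $(x_k,a_k)$. We give them the strengths $\lambda^{-2d-1}\Gamma^k$ and the core parameters $\beta(\Gamma^k)-\frac12\log\lambda$. The logarithm compensates the scaling law $S[\lambda\gamma]=\lambda^{-1}(S[\gamma]+\frac12\log\lambda\;t\times\kappa)$.

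For a smooth vector field $G$ near $x_k$, set
$$
\mathcal J_k[G]=\lambda^{-2d-1}\sum_{i=0}^d\Gamma^k_i\oint G\cdot dx,
$$
where the $i$--th integral is taken over the $i$--th ring of the cluster. This is a smooth function of $(\lambda,\mu_k,\zeta_k)$, including at $\lambda=0$. Indeed, the displacement changes each integral by $\lambda^{2d+2}$ times a smooth function. The integral over a round circle is a smooth even function of the radius that vanishes at zero, and in its Taylor expansion the moments cancel the negative powers of $\lambda$. By \eqref{piz}, if $\curl G=\nabla\psi$, the value at $\lambda=0$ is $\langle\mu_k,\psi\rangle$. It follows that the field of the cluster away from $x_k$ is smooth in the same variables, and equals $\nabla\Phi_{\mu_k}$ at $\lambda=0$.

\smallskip
\emph{The equations.} Let $E_k$ be the field created near $x_k$ by the link and the other clusters. Multiplied by $\lambda^{-2d-1}$, the equilibrium equation of the $k$--th cluster reads
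$$
F^k:=\lambda^{-2d-2}F^\circ(\lambda^{2d+2}\zeta_k,\Gamma^k)+\big(E_k\cdot n_1/\Gamma_i^k,\ E_k\cdot n_2/\Gamma^k_i\big)_i=0 ,
$$
where $E_k$ is evaluated on the $i$--th ring. By \eqref{noether}, the total wrench on this cluster is $w_k^\lambda(K)=\mathcal J_k[E_k\times K]$. Let $\mathfrak k_k$ be spanned by the translations and by the rotations around lines through $x_k$ orthogonal to $a_k$. Let $\tilde w_k$ be the wrench that equals $w_k^\lambda$ on $\mathfrak k_k$ and vanishes on $\sR_k$. The space of families of wrenches with $w_k(\sR_k)=0$ has dimension $5M$, and $\mathcal W$ has codimension six in it. Fix a projection $\mathcal P$ onto $\mathcal W$. Denoting by $F^L$ the equation of the link in the field of the clusters, we solve
\begin{equation}\label{sys}
F^L=0,\qquad\Pi^\circ F^k=0\quad(1\le k\le M),\qquad\mathcal P\tilde w=0,
\end{equation}
for the displacement $\xi$ of the link, $(\zeta_k)_k$ and $\mu$.

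This system is smooth up to $\lambda=0$, where it is triangular. The first equation gives the link $\gamma(\mu)$. By \eqref{wmu}, the third one then becomes \eqref{bal}. The second one is affine in $\zeta_k$, with invertible linear part. By Proposition \ref{Pbal}, there is a solution with $\mu=\mu^*$ at which the differential is onto, with a finite dimensional kernel. The Implicit Function theorem gives solutions for small $\lambda>0$, and the differential remains onto.

\smallskip
\emph{The remaining equations.} For these solutions, $F^k$ lies in the five--dimensional space $\ker\Pi^\circ$. Rescale the cluster to unit size. By Proposition \ref{Prings}, the pairing between $\ker\Pi^\circ$ and $\mathfrak k_k$ given by \eqref{noether} is nondegenerate, uniformly for small $\lambda$. On the other hand, the normal part of the rotation around the axis is $O(\lambda^{2d+2})$ on the rings. Under the rescaling, torques are divided by $\lambda$ relative to forces. Hence $\tilde w_k=0$ implies $F^k=0$, and
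$$
|w_k^\lambda(\sR_k)|\lesssim\lambda^{2d+2}|\tilde w_k| .
$$
Since $F^L=0$, the identity \eqref{noether} for the whole configuration gives $\sum_kw_k^\lambda=0$. Thus $|\sum_k\tilde w_k|\lesssim\lambda^{2d+2}|\tilde w|$. The map $\tilde w\mapsto\sum_k\tilde w_k$ is injective on $\ker\mathcal P$, so $\tilde w=0$. We have found an equilibrium.

For fixed $\lambda>0$, the left side of \eqref{sys} is obtained from the full map $F$ by a linear surjection with a kernel of dimension six, which depends smoothly on the unknowns. Since its differential is onto and $F=0$, the range of $DF$ has codimension at most six. A nonzero Killing field tangent to closed curves is a rotation, and the curves are then coaxial circles. This is impossible here, because $a_1$ and $a_2$ are not parallel. So the equilibrium is regular. Finally, the rings of each cluster are close to concentric coplanar circles, and different clusters lie in disjoint balls.
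\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We make the choices in the following order. First we take the analytic perturbation of $L$ and the function $\Phi^0$ of Lemma \ref{Lhold}. Then we choose the dipoles of Lemma \ref{Lrunge} and the ball around $\mu^0$ so that $\gamma(\mu)$ is close to $L$ in $\mathscr C^1$ and $\sum_k\nabla\Phi_{\mu_k}$ is small outside $O$, for every $\mu$ in that ball. Proposition \ref{Pbal} gives $\mu^*$ and $d$. For small $\lambda$, Proposition \ref{Pglue} gives a regular equilibrium whose link is within $\delta/2$ of $L$, and whose field is within $\delta/2$ of $\sum_j\Gamma_jB[L_j]$ outside $O$. Theorem \ref{Tdes}, applied to this equilibrium with $\e$ small, yields a stationary flow with the properties (1), (2) and (3).
\end{proof}

\end{document}
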